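\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{P}}

\begin{document}

\title[Uniform cones of dimension four]{Uniform cones of dimension four split off a line:\\ an approach via periods and comparison geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conical $4$-uniform measure, in a Euclidean space of any dimension, is the product of a line and a conical $3$-uniform measure. This was known in codimension one, by the theorem of Kowalski and Preiss.

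The proof treats the area of a small sphere in the link as a period of an algebraic variety. The monodromy of this period forces each smooth piece of the link to reach two antipodal points, and a maximal diameter argument then gives the splitting.
\end{abstract}

\maketitle

\section{Introduction}

The area measure of an $m$-plane gives the same mass to all balls of a given radius centred on the plane. It is natural to ask which other measures do so. A nonzero Radon measure $\mu$ on $\R^N$ is called \emph{$m$-uniform} if
\begin{equation}\label{eq:unif}
\mu(B(x,r))=\omega_m r^m\qquad\text{for all $x\in\operatorname{supp}\mu$ and $r>0$,}
\end{equation}
where we normalize the constant $\omega_m$ to be the volume of the unit ball of $\R^m$. It is \emph{flat} if its support is an $m$-plane, and \emph{conical} if $\mu(rA)=r^m\mu(A)$ for all $r>0$ and all Borel sets $A$.

These measures are at the heart of Preiss's proof that measures with positive and finite density are rectifiable, see \cite{P,DL}. The conical ones play a special role, because every uniform measure has a unique tangent at each point of its support and at infinity, and these tangents are conical. The classification of uniform measures, even of the conical ones, has been an open problem since \cite{P,KoP}.\medskip

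For $m\le2$ all uniform measures are flat \cite{P}. In dimension three, the light cone
\[
C_0=\{x\in\R^4: x_4^2=x_1^2+x_2^2+x_3^2\}
\]
carries a uniform measure, and Nimer \cite{N2} found infinitely many more examples, the first of which is
\[
C_1=\{x\in\R^5: x_4^2=x_1^2+x_2^2+x_3^2,\ x_5^2=2x_4^2\}.
\]
The following classification results are due to Kowalski and Preiss \cite{KoP} and to Nimer \cite{N2}, respectively.

\begin{theorem}\label{thm:known}
\begin{enumerate}[label={\rm(\alph*)}]
\item Up to an isometry, the support of a nonflat $m$-uniform measure in $\R^{m+1}$ is $C_0\times\R^{m-3}$.
\item The support of a conical $3$-uniform measure in $\R^N$ is a cone over finitely many disjoint round $2$-spheres in $\sph^{N-1}$. If $N=5$, it is congruent to a $3$-plane, to $C_0$ or to $C_1$.
\end{enumerate}
\end{theorem}

For $m\ge4$ and codimension at least two, the results we know of concern regularity. The support is an analytic variety \cite{KiP}, it is uniformly rectifiable \cite{T}, and it is a $C^{1,\alpha}$ manifold away from a closed set of dimension at most $m-3$, see \cite{PTT,N1}.\medskip

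In this paper we settle the conical case of dimension four, with no restriction on the codimension and no regularity assumption.

\begin{theorem}\label{thm:main}
A measure $\mu$ on $\R^N$ is conical and $4$-uniform if and only if, after a rotation,
\[
\mu=\nu\times\LL^1,
\]
where $\nu$ is a conical $3$-uniform measure on $\R^{N-1}$.
\end{theorem}

Thus no new uniform cone appears in dimension four, and the vertex of a $4$-uniform cone is never an isolated singularity. We also obtain an explicit list in codimension two, and information in every dimension.

\begin{corollary}\label{cor:main}
\begin{enumerate}[label={\rm(\alph*)}]
\item The support of a conical $4$-uniform measure in $\R^6$ is congruent to a $4$-plane, to $C_0\times\R$ or to $C_1\times\R$.
\item Let $\mu$ be any $m$-uniform measure, with $m\ge4$. Outside a set of Hausdorff dimension at most $m-5$, which is empty if $m=4$, the tangent of $\mu$ at each point of its support is, up to a rotation, $\nu\times\LL^{m-3}$ for some conical $3$-uniform measure $\nu$.
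\end{enumerate}
\end{corollary}

We do not decide whether every $4$-uniform measure is a translate of a conical one, and we do not classify cones of dimension five or more.\medskip

The proof takes place on the link $\Sigma=\operatorname{supp}\mu\cap\sph^{N-1}$. As in \cite{KoP,N2}, expanding \eqref{eq:unif} for small radii gives a relation between curvatures. For a two-dimensional link this relation forces umbilicity, which leads to Theorem~\ref{thm:known}(b). For a three-dimensional link it leaves much more freedom, but it does imply that the sectional curvatures are at least $1$. So it suffices to show that every smooth piece of $\Sigma$ has diameter $\pi$, the largest value that such curvature allows.

We obtain this from complex algebraic geometry. The derivative of the volume of a small ball in $\Sigma$ is the integral of an algebraic form over a vanishing cycle, and \eqref{eq:unif} tells us its monodromy. The use of monodromy to study volume functions goes back to Newton's lemma on ovals and was developed by Arnold and Vassiliev, see \cite{V}. Picard--Lefschetz theory and semisimplicity also enter Shan's recent solution \cite{Sh} of Arnold's problem on algebraically integrable convex bodies. In those problems one has information on all hyperplanes. Here we only control hyperplanes whose normal belongs to $\Sigma$, so we cannot assume general position. An argument with weights takes its place.\medskip

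Section~\ref{sec:heur} illustrates the strategy on the light cone. Section~\ref{sec:local} describes the local structure of the link. In Section~\ref{sec:periods} we construct a cohomology class from the periods, and in Section~\ref{sec:proof} we use it to prove Theorem~\ref{thm:main}. Corollary~\ref{cor:main} is proved in Section~\ref{sec:add}. Appendix~\ref{app} contains a regularity estimate.

\section{Passing through the vertex: a heuristic discussion}\label{sec:heur}

This section is only motivation and is not used in the proofs.

For $a,\rho>0$ and $\omega_0\in\sph^2$ we have
\[
\int_{\sph^2}e^{-|a\omega_0-\rho\omega|^2}\rho^2\,d\omega=\frac{\pi\rho}{a}\Big(e^{-(a-\rho)^2}-e^{-(a+\rho)^2}\Big).
\]
This is a form of Bochner's relation between radial functions on $\R^3$ and odd functions on $\R$, see \cite[Chapter III]{St}. For $x=(a\omega_0,a)\in C_0$ it gives
\[
\int_{C_0}e^{-|x-y|^2}\,d\HH^3(y)=\frac\pi a\int_{L_+\cup L_-}\rho\, e^{-|(a,a)-(\rho,\zeta)|^2}\,d\HH^1(\rho,\zeta),
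\]
where $L_\pm$ are the full lines $\{\zeta=\pm\rho\}$. The first line contributes $\pi^{3/2}$, as a $3$-plane would, and the second contributes nothing because the integrand is odd. By scaling, $C_0$ is uniform. Note that the natural variable is a \emph{signed} distance to the vertex, which changes sign when one passes to the opposite nappe.

The link of $C_0\times\R$ consists of two spindles joined at two antipodal tips. A priori, the link of another cone might contain closed smooth pieces, or necklaces of many short spindles. To exclude them, we attach to each smooth point $x$ a closed $2$-form, defined away from $\pm x$, with nonzero flux out of $x$.

If the piece containing $x$ does not contain $-x$, this flux has to leave through the tips. The sign change above will show that a tip which carries any flux carries at least half of it. A version of Abel's theorem will show that the distances to the tips, weighted by their fluxes, have constant sum. Since the piece is three-dimensional, this requires two antipodal tips.

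\section{Uniform measures and their links}\label{sec:local}

\subsection{Notation}
Let $\mu$ be $m$-uniform, with support $M$. For $x\in M$ we set $\mu_{x,r}(A)=r^{-m}\mu(x+rA)$. We fix $\varphi\in C_c(B(0,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,1)$, and we define the weakly continuous functional
\[
\FF(\mu)=\min_V\int\varphi(y)\operatorname{dist}(y,V)^2\,d\mu(y),
\]
where $V$ ranges over the linear $m$-planes. We use the following known facts; see also \cite{DL} and \cite[Section 2]{N1}.

\begin{enumerate}[label={\rm(U\arabic*)}]
\item\label{U1} The measure $\mu$ is the restriction of $\HH^m$ to $M$. The $m$-uniform measures whose support contains the origin form a weakly compact family, and weak convergence implies local Hausdorff convergence of the supports.
\item\label{U2} As $r\to0$, $\mu_{x,r}$ converges to a conical $m$-uniform measure $T_x$, the \emph{tangent} at $x$ \cite[3.11]{P}. We call $x$ \emph{flat} if $T_x$ is flat.
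\item\label{U3} There is $\varepsilon_0=\varepsilon_0(m,N)>0$ such that $\mu$ is flat whenever $\FF(\mu_{x,r})\le\varepsilon_0$ for all large $r$ \cite{P}.
\item\label{U4} Near a flat point, $M$ is a $C^{1,\alpha}$ submanifold for some $\alpha>0$ \cite{PTT}.
\item\label{U5} If $\mu$ is conical, then $M$ is a real algebraic set and $M=-M$ \cite{KiP,N1}. For a unit vector $x\in M$, the image of $\mu$ under $y\mapsto(|y|,x\cdot y)$ is the image of $\LL^m$ under $y\mapsto(|y|,y_1)$ \cite[3.10]{P}.
\end{enumerate}

By uniqueness for the Laplace transform, \eqref{eq:unif} is equivalent to $\int e^{-t|x-y|^2}d\mu(y)=(\pi/t)^{m/2}$ for all $x\in M$ and $t>0$. Consequently,
\begin{equation}\label{eq:product}
\text{$\nu\times\LL^k$ is $m$-uniform if and only if $\nu$ is $(m-k)$-uniform.}
\end{equation}

\subsection{Smooth convergence at flat points}
We need a quantitative version of \ref{U4}. The first step of its proof is the connectedness argument of \cite{P,N1}.

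\begin{proposition}\label{prop:conv}
The support of a uniform measure is a $C^\infty$ submanifold near each flat point. Moreover, if $m$-uniform measures $\mu_j$ converge weakly to $\mu$ and $x_0$ is a flat point of $\mu$, then near $x_0$ the supports $M_j$ are eventually smooth and converge smoothly to $M$ with multiplicity one.
\end{proposition}

\begin{proof}
The first assertion follows from \ref{U4} and Proposition~\ref{prop:reg}. For the second, we claim that if $x_j\in M_j$, $x_j\to x_0$ and $r_j\to0$, then
\begin{equation}\label{eq:claim}
\FF\big((\mu_j)_{x_j,r_j}\big)<\varepsilon_0\quad\text{for large $j$.}
\end{equation}
Suppose that this fails along a subsequence. Choose $\rho>0$ with $\FF(\mu_{x_0,r})<\varepsilon_0$ for all $r\le\rho$, and let $s_j$ be the largest $s\in[r_j,\rho]$ such that $\FF((\mu_j)_{x_j,s})\ge\varepsilon_0$. Then $s_j\to0$, by continuity of $\FF$. A limit $\nu$ of $(\mu_j)_{x_j,s_j}$ satisfies $\FF(\nu)\ge\varepsilon_0$, and $\FF(\nu_{0,r})\le\varepsilon_0$ for all $r>1$. This contradicts \ref{U3} and proves \eqref{eq:claim}.

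By \eqref{eq:claim} and \ref{U3}, every limit of such a sequence $(\mu_j)_{x_j,r_j}$ is flat. Also, a nonflat tangent has $\FF>\varepsilon_0$. Hence for large $j$ all points of $M_j$ in a fixed neighbourhood of $x_0$ are flat, and $M_j$ is smooth there.

Let $A_j$ be the second fundamental form of $M_j$. Where $|A_j|$ is bounded, every point of $M_j$ lies on a graph of definite size. By \eqref{eq:unif}, two such sheets cannot come close to each other. Proposition~\ref{prop:reg} then bounds all derivatives of the graph. So it remains to bound $|A_j|$ near $x_0$.

Suppose that $|A_j(y_j)|\to\infty$ with $y_j\to x_0$. Set $\rho_j=|A_j(y_j)|^{-1/2}$, let $x_j$ maximize $(\rho_j-|x-y_j|)|A_j(x)|$ on $M_j\cap B(y_j,\rho_j)$, and let $r_j=|A_j(x_j)|^{-1}$. The sets $(M_j-x_j)/r_j$ have $|A|=1$ at the origin, and $|A|\le2$ on balls whose radii tend to infinity. By the previous paragraph, a subsequence converges smoothly to a nonflat limit. This is a contradiction.
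\end{proof}

\subsection{The link of a four-dimensional cone}
From now until the end of Section~\ref{sec:proof}, $\mu$ is conical and $4$-uniform, and $\Sigma=M\cap\sph^{N-1}$. We write $\vartheta(x,y)=\arccos(x\cdot y)$ for the spherical distance. By \ref{U5}, for every $x\in\Sigma$ and every continuous $g$,
\begin{equation}\label{eq:link}
\int_\Sigma g(x\cdot y)\,d\HH^3(y)=4\pi\int_{-1}^1g(t)\sqrt{1-t^2}\,dt.
\end{equation}
Let $\Reg$ be the set of flat points of $\mu$ in $\Sigma$, and let $\Sing=\Sigma\setminus\Reg$. Both are symmetric about the origin.

\begin{lemma}\label{lem:link}
\begin{enumerate}[label={\rm(\alph*)}]
\item For $p\in\Sing$, the support of $T_p$ is $C_p\times\R p$, where $C_p\subset p^\perp$ is a cone over finitely many disjoint round $2$-spheres of radii less than $1$. As $r\to0$, the sets $(\Sigma-p)/r$ converge to $C_p$ smoothly and with multiplicity one away from the origin.
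\item The set $\Sing$ is finite, and $\Reg$ is a real analytic $3$-manifold.
\item All sectional curvatures of $\Reg$ are at least $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\mu_{p,r}$ is conical about $-p/r$, so $T_p$ is invariant under translations along $p$. By \eqref{eq:product} and Theorem~\ref{thm:known}(b), its support is $C_p\times\R p$, with $C_p$ a cone over disjoint round spheres. Their total area is $4\pi$ and $T_p$ is not flat, so their radii are less than $1$. All points of $C_p\times\R p$ off the axis are flat. We apply Proposition~\ref{prop:conv} there and intersect with the spheres $(\sph^{N-1}-p)/r$, which converge to the transversal hyperplane $p^\perp$. This proves (a).

By (a) the points of $\Sing$ are isolated, and by \ref{U4} the set $\Sing$ is closed. Hence it is finite. Then $\Reg$ is semialgebraic and $C^\infty$, and therefore real analytic \cite[Proposition 8.1.8]{BCR}.

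For (c), we use the expansion of Karp and Pinsky \cite{KaP}: on a smooth $m$-dimensional submanifold of $\R^N$ with second fundamental form $A$ and $H=\operatorname{tr}A$, the extrinsic ball of radius $r$ has volume
\[
\omega_mr^m\Big(1+\frac{2|A|^2-|H|^2}{8(m+2)}\,r^2+o(r^2)\Big).
\]
At a point of $\Reg$, the form $A$ of the cone $M$ is that of $\Reg$ in $\sph^{N-1}$, extended by zero in the radial direction. Thus, in any orthonormal frame of $\Reg$,
\[
0=2|A|^2-|H|^2=|A_{11}+A_{22}-A_{33}|^2+4|A_{13}|^2+4|A_{23}|^2-4\big(A_{11}\cdot A_{22}-|A_{12}|^2\big).
\]
The last bracket is therefore nonnegative, which is a case of Chen's inequality \cite{Ch}. The Gauss equation gives (c).
\end{proof}

By (a), a small punctured neighbourhood of $p\in\Sing$ in $\Sigma$ is a disjoint union of copies of $\sph^2\times(0,1)$, one for each sphere in the link of $C_p$. We call them the \emph{ends} at $p$.

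\section{Periods and their consequences}\label{sec:periods}

\subsection{Notation}
We extend the dot product bilinearly to $\C^N$. Let $X\subset\{y\cdot y=1\}$ be the complex Zariski closure of $\Sigma$. It has pure dimension three, and $X\cap\R^N=\Sigma$ by \ref{U5}.

In the normalization of $X$, let $X^\circ$ be the Zariski open set of smooth points at which the pullback of $dy\cdot dy$ is nondegenerate. At such a point this quadratic form has two volume forms, which differ by a sign. They define an unramified double cover $\hat X\to X^\circ$ and a regular $3$-form $\Omega$ on $\hat X$. In expressions such as $x\cdot y$ and $\vartheta(x,y)$, points of $\hat X$ stand for their images in $\C^N$.

The complexification of a germ of $\Reg$ is a smooth analytic branch of $X$, and so it determines a point of $X^\circ$. In this way $\Reg$ embeds in $X^\circ$, and its orientation cover $\hat\Reg$ embeds in $\hat X$ as a totally real submanifold of maximal dimension. On $\hat\Reg$, the form $\Omega$ is the Riemannian volume form.

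We fix a connected component $U$ of $\Reg$, a component $\hat U$ of $\hat\Reg$ above it, and the component $Y$ of $\hat X$ which contains $\hat U$. Then $Y$ is a smooth irreducible quasi-projective variety, in which $\hat U$ is Zariski dense. We set
\[
W=\big\{(x,y,z)\in Y\times Y\times(\C\setminus\{0,1,-1\}) : z+z^{-1}=2\,x\cdot y\big\}.
\]
This is an unramified double cover of $\{x\cdot y\ne\pm1\}\subset Y\times Y$, with involution $\sigma(x,y,z)=(x,y,z^{-1})$.

For $x\in\hat U$ and small $\theta>0$, we consider the $2$-cycle in $W$
\[
\gamma=\big\{(x,y,e^{i\theta}): y\in\hat U,\ \vartheta(x,y)=\theta\big\},
\]
oriented as the boundary of $\{y\in\hat U:\vartheta(x,y)\le\theta\}$. It consists of one small sphere if $U$ is orientable, and of two otherwise. Its class in $H_2(W,\Q)$ does not depend on $x$ or $\theta$.

\subsection{A class with nonzero flux}
The following result is our main tool.

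\begin{proposition}\label{prop:class}
There is $\beta\in H^2(W,\Q)$ such that $\sigma^*\beta=-\beta$ and $\beta(\gamma)\ne0$.
\end{proposition}

We will use two theorems of Deligne. Let $\overline W$ be a smooth projective variety, and suppose that a dense Zariski open subset of it is a smooth projective family over a smooth connected variety $S$, with fibre $\overline F$. Then:
\begin{enumerate}[label={\rm(D\arabic*)}]
\item\label{D1} the representation of $\pi_1(S)$ on $H^2(\overline F,\Q)$ is semisimple \cite[4.2.6]{D};
\item\label{D2} every invariant class in $H^2(\overline F,\Q)$ is the restriction of a class in $H^2(\overline W,\Q)$ \cite[4.1.1]{D}.
\end{enumerate}
We also use the $\ell$-adic description of vanishing cycles \cite[Expos\'es XIV and XV]{SGA}:
\begin{enumerate}[label={\rm(D\arabic*)},start=3]
\item\label{D3} Let $f$ be a regular function on a smooth threefold over a field $k\subset\C$, with a nondegenerate $k$-rational critical point of value $t_0$. The absolute Galois group of $k((t-t_0))$ preserves the line spanned by the vanishing cycle in the homology $H_2(\,\cdot\,,\Q_\ell)$ of the nearby fibre. It acts on this line as on $\Q_\ell(1)$, up to a sign.
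\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:class}]
\emph{Step 1: the involution.} The function $f_x(y)=x\cdot y$ has a nondegenerate maximum at the centre of each sphere of $\gamma$. In suitable real analytic coordinates $v$ it equals $\cos\sqrt{v\cdot v}$, and the sphere is parametrized by $v=\theta\omega$, $z=e^{i\theta}$, with $\omega\in\sph^2$. Let $\theta$ move to $-\theta$ along a half circle in $\C$. The antipodal map of $\sph^2$ has degree $-1$, so we obtain
\begin{equation}\label{eq:odd}
\sigma_*\gamma=-\gamma\quad\text{in }H_2(W,\Q).
\end{equation}
The same path shows that $W$ is connected. By \eqref{eq:odd}, it suffices to find any class $\beta$ with $\beta(\gamma)\neq0$, since we can then replace it by $\beta-\sigma^*\beta$.

\emph{Step 2: the family of surfaces.} Consider the dominant map $W\to Y\times\C^*$ given by $(x,y,z)\mapsto(x,z)$. By resolution of singularities, $W$ is the complement of a simple normal crossing divisor in a smooth projective variety $\overline W$, on which this map extends to a morphism into a compactification of $Y\times\C^*$. Over a dense Zariski open set $S\subset Y\times(\C\setminus\{0,1,-1\})$, the extension is smooth on $\overline W$ and on all strata of the divisor. The fibres $F\subset\overline F$ of $W\subset\overline W$ then form a locally trivial family of pairs over $S$.

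Choose $x_0\in\hat U$ such that $\{x_0\}\times\C^*$ meets $S$. We take $s_0=(x_0,e^{i\theta_0})\in S$ as base point, with $\theta_0>0$ small. In the homology $H_2(F,\Q)$ of the fibre over $s_0$, let
\[
L=\operatorname{span}\{g\gamma: g\in\pi_1(S)\},\qquad L'=\operatorname{span}\{g\gamma-\gamma: g\in\pi_1(S)\}.
\]
Thus $L/L'$ is the space of coinvariants of $L$, and it is spanned by $\gamma$.

\emph{Step 3: $\gamma\notin L'$.} The Gelfand--Leray form $\Omega/df_x$, taken in the variable $y$, is a holomorphic $2$-form on each fibre. Its integral over a locally constant family of cycles is holomorphic in $(x,z)$. By \eqref{eq:link} and the coarea formula, there is a constant $c\ne0$ such that
\begin{equation}\label{eq:period}
\int_\gamma\frac{\Omega}{df_x}=c\,(z-z^{-1})
\end{equation}
for all $(x,z)$ near $s_0$ with $x\in\hat U$ and $|z|=1$. These points form a totally real submanifold of maximal dimension, so \eqref{eq:period} holds in a full neighbourhood of $s_0$. Its right-hand side is single valued on $S$. By analytic continuation, all the cycles $g\gamma$ have the same nonzero period. The period therefore vanishes on $L'$ but not on $\gamma$.

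\emph{Step 4: the class survives in the compact fibre.} Let $K$ be the kernel of the map $H_2(F,\Q)\to H_2(\overline F,\Q)$. We claim that
\begin{equation}\label{eq:survive}
\gamma\notin L'+K.
\end{equation}
Choose a finitely generated field $k\subset\C$ over which all the above varieties and maps, the deck transformation $\iota$ of $\hat X$, and the point $s_0$ are defined. We extend coefficients to $\Q_\ell$. The \'etale fundamental group $\Pi$ of $S$ over $k$ acts on $H_2(F,\Q_\ell)$. Its geometric subgroup is normal, contains the image of $\pi_1(S)$ as a dense subgroup, and has quotient $\operatorname{Gal}(\bar k/k)$.

Restricting to the curve $\{x_0\}\times\C^*$ near $z=1$ maps the absolute Galois group $D$ of $k((z-1))$ into $\Pi$. Since $D$ surjects onto $\operatorname{Gal}(\bar k/k)$, it generates $\Pi$ together with the geometric subgroup. The cycle $\gamma$ is the vanishing cycle of $f_{x_0}$ at $x_0$, or its image under $1-\iota_*$ if $U$ is not orientable. By \ref{D3}, the group $D$ acts on the line of $\gamma$ as on $\Q_\ell(1)$, up to a sign. It follows that $L$ and $L'$ are stable under $\Pi$. Moreover, $\Pi$ acts on the line $L/L'$ through $\operatorname{Gal}(\bar k/k)$, as on $\Q_\ell(1)$ up to a sign.

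If \eqref{eq:survive} failed, $L/L'$ would be a quotient of $L\cap K$. By the exact sequence of the pair and duality, $K$ is a quotient of
\[
H_3(\overline F,F;\Q_\ell)\cong H^1(\overline F\setminus F,\Q_\ell)(2),
\]
as a representation of $\operatorname{Gal}(\bar k/k)$ acting through the rational point $s_0$. Spread out the projective curve $\overline F\setminus F$ over a finitely generated subring of $k$, and take a general closed point, with residue field of $q$ elements. By Weil's theorem for curves, the eigenvalues of the geometric Frobenius on the last space have modulus at most $q^{1/2-2}$. Its eigenvalue on $L/L'$ is $\pm q^{-1}$. This contradiction proves \eqref{eq:survive}.

\emph{Step 5: conclusion.} By \eqref{eq:survive}, the image of $L$ in $H_2(\overline F,\Q)$ carries a $\pi_1(S)$-invariant linear form which is nonzero on $\gamma$. By \ref{D1}, this form extends to an invariant class in $H^2(\overline F,\Q)$. By \ref{D2}, that class comes from $\overline W$. Its restriction to $W$ is the class required in Step~1.
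\end{proof}

\section{Antipodal points and the splitting}\label{sec:proof}

\subsection{Every smooth piece reaches two antipodal points}
We now carry out the flux argument sketched in Section~\ref{sec:heur}.

\begin{proposition}\label{prop:anti}
The closure of every connected component $U$ of $\Reg$ contains a pair of antipodal points.
\end{proposition}

\begin{proof}
Suppose that $\overline U\cap(-\overline U)=\varnothing$. We keep the notation of Section~\ref{sec:periods}, and we set $P=\overline U\setminus U\subset\Sing$ and $Y_\R=Y\cap\hat\Reg$. Removing from $\hat U$ the points at distance less than a small $\varepsilon$ from $P$ leaves a compact oriented manifold $\hat U_\varepsilon$. Its boundary is $\sum_{p\in P}\lambda_p$, where $\lambda_p$ is a union of $2$-spheres near $p$.

\emph{Step 1: the fluxes.} For $p\in P$, let
\[
Y_p=\big\{(x,z)\in Y\times(\C\setminus\{0,1,-1\}): z+z^{-1}=2\,x\cdot p\big\}.
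\]
This is an unramified double cover of a connected Zariski open subset of $Y$. Given $(x,z)\in Y_p$, and for $\varepsilon$ small enough, the cycle $\{x\}\times\lambda_p$ has a unique lift to $W$ with third coordinate close to $z$. Let $b_p(x,z)$ be the value on this lift of the class $\beta$ from Proposition~\ref{prop:class}. It does not depend on $\varepsilon$, it is locally constant on $Y_p$, and
\begin{equation}\label{eq:bp}
b_p(x,z^{-1})=-b_p(x,z).
\end{equation}
For $x\in Y_\R$ we define
\[
\Phi(x)=\sum_{p\in P}b_p\big(x,e^{i\vartheta(x,p)}\big).
\]
The map $y\mapsto(x,y,e^{i\vartheta(x,y)})$ sends $\hat U_\varepsilon\setminus\{y:x\cdot y=\pm1\}$ continuously into $W$. Hence Stokes' theorem gives
\[
\Phi(x)=0\ \text{ if $x$ does not lie above $U\cup(-U)$},\qquad \Phi(x)=\beta(\gamma)\neq0\ \text{ if $x\in\hat U$}.
\]
In particular, $P$ is not empty.

The deck transformation $\iota$ and the involution induced by $y\mapsto-y$ generate a group $(\mathbb Z/2)^2$ of automorphisms of $\hat X$. Let $G$ be the subgroup which preserves $Y$. An element $g\in G$ acts on $W$ by sending $(x,y,z)$ to $(gx,y,z)$ if $g$ covers the identity, and to $(gx,y,-z^{-1})$ otherwise. This action commutes with $\sigma$, and replacing $\beta$ by $g^*\beta$ replaces $\Phi$ by $\Phi\circ g$.

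Decomposing $\beta$ under $G$ and rescaling, we may assume that $g^*\beta=\pm\beta$ for all $g\in G$, and that $\beta(\gamma)=1$. Every point of $Y_\R$ above $U\cup(-U)$ belongs to $G\hat U$. Therefore
\begin{equation}\label{eq:values}
\Phi(Y_\R)\subset\{0,1,-1\}\qquad\text{and}\qquad\sum_{p\in P}\beta_p=1,
\end{equation}
where $\beta_p$ denotes the constant value of $b_p(x,e^{i\vartheta(x,p)})$ for $x\in\hat U$.

\emph{Step 2: each $\beta_p$ is $0$, $\frac12$ or $1$.} Fix $p\in P$. We first construct an analytic arc which passes through $p$ with odd order. Take a unit vector $v\in C_p$ tangent to an end of $U$, and let $T$ be the tangent space of $C_p$ at $v$. By Lemma~\ref{lem:link}(a), there is an open cone $\Gamma\ni v$ such that, near $p$, the set $\Sigma\cap(p+\Gamma)$ lies in $U$ and is a graph over a subset of $p+T$. This subset contains a truncated conical neighbourhood of the direction $v$.

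Let $Z\subset X$ be the algebraic set of points which are singular, or at which $dy\cdot dy$ degenerates. It has dimension at most two. So, for a general $v'\in T$ close to $v$, the semialgebraic arc of our graph above the ray $p+\R_+v'$ avoids $Z$ near $p$. By Puiseux's theorem, this arc has an analytic parametrization
\[
c(\tau)=p+\tau^qv'+w(\tau),\qquad w(\tau)\perp T,\qquad w(\tau)=O(\tau^q),
\]
for small $\tau>0$, and we take the integer $q\ge1$ minimal. Then $c(\tau)\in X\setminus Z$ for small complex $\tau\ne0$, and $c(\tau)\in\Reg$ for small real $\tau\ne0$. If $q$ were even, $c(\tau)$ and $c(-\tau)$ would be points of $\Sigma\cap(p+\Gamma)$ with the same projection. They would coincide, against the minimality of $q$. Thus $q$ is odd.

Let $\tau$ run along a half circle from a small $\tau_0>0$ to $-\tau_0$, and lift the path $c(\tau)$ to $Y$, starting in $\hat U$. The lift ends at a point $x'\in Y_\R$. Since $1-c\cdot p=\frac12(c-p)\cdot(c-p)$, the analytic continuation of $\sqrt{1-(c\cdot p)^2}$ is $\tau^qu(\tau)$, with $u$ real analytic and $u(0)>0$. It is negative at $-\tau_0$. Hence $e^{i\vartheta(\cdot,p)}$ continues to $e^{-i\vartheta(x',p)}$.

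For the other points $p'\in P$ we have $p'\neq\pm p$, so $e^{i\vartheta(\cdot,p')}$ continues to $e^{i\vartheta(x',p')}$. By \eqref{eq:bp}, we get $\Phi(x')=1-2\beta_p$, and the claim follows from \eqref{eq:values}.

\emph{Step 3: a relation of Abel type.} We show that
\begin{equation}\label{eq:abel}
\sum_{p\in P}\beta_p\,\vartheta(x,p)\quad\text{is constant for $x\in U$.}
\end{equation}
The function $b_p$ takes only the values $\pm\beta_p$. If $\beta_p\ne0$, then \eqref{eq:bp} shows that the cover $Y_p$ is disconnected. Its sheet $\{b_p=\beta_p\}$ is then the graph of a nonvanishing regular function $z_p$, and $z_p=e^{i\vartheta(\cdot,p)}$ on $\hat U$.

Let $h$ be a smooth, even, $2\pi$-periodic function which vanishes near $0$ and $\pi$ and has integral $1$ over a period. The closed form $\kappa=h(\arg z)\,d\arg z$ on $\C^*$ computes winding numbers and is odd under $z\mapsto z^{-1}$. Represent $\beta$ by a smooth closed form which is odd under $\sigma$. Then $\kappa\wedge\beta$ is invariant under $\sigma$, and it vanishes where $x\cdot y$ is close to $\pm1$. So it descends to a smooth closed $3$-form $\eta$ on all of $Y\times Y$.

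Let $\alpha$ be a smooth loop in $Y'=\{x\in Y: x\cdot p\ne\pm1\text{ for all }p\in P\}$, and take $\varepsilon$ small. The preimage of $\alpha\times\lambda_p$ in $W$ is parametrized by the product of $\lambda_p$ with the preimage of $\alpha$ in $Y_p$. By the K\"unneth formula, the integral of $\eta$ over $\alpha\times\lambda_p$ is $0$ if $\beta_p=0$, and is $\beta_p\operatorname{wind}(z_p\circ\alpha)$ otherwise. Stokes' theorem on $\alpha\times\hat U_\varepsilon$ gives
\[
\sum_{\beta_p\neq0}\beta_p\operatorname{wind}(z_p\circ\alpha)=0.
\]
Thus the nonvanishing regular function $\prod_{\beta_p\ne0}z_p^{2\beta_p}$ has winding number zero along every loop in $Y'$. It therefore has neither zeros nor poles on a smooth projective compactification of $Y'$, and so it is constant. Restricting to $\hat U$ proves \eqref{eq:abel}.

\emph{Step 4: conclusion.} By \eqref{eq:values} and Step~2, the function in \eqref{eq:abel} is $\frac12(\vartheta(x,p)+\vartheta(x,p'))$ for some $p,p'\in P$, possibly equal. Letting $x\to p$, we find
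\[
\vartheta(x,p)+\vartheta(x,p')=\vartheta(p,p')<\pi\qquad\text{for all }x\in U.
\]
So $U$ lies in the shortest arc from $p$ to $p'$. This is impossible, since $U$ has dimension three.
\end{proof}

\subsection{Maximal diameter}
We call a great semicircle from $p$ to $-p$ a \emph{meridian} with poles $\pm p$. The next lemma adapts Cheng's maximal diameter theorem \cite{Cg} to our singular setting.

\begin{lemma}\label{lem:cheng}
Let $U$ be a component of $\Reg$, and suppose that $\pm p\in\overline U$. Then $\overline U$ is a union of meridians with poles $\pm p$, and $\overline U\cap\Sing\subset\{p,-p\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:link}(a), the completion of $U$ for its intrinsic distance is a compact length space, obtained by adding one tip for each end.

No shortest path has a tip as an interior point. Indeed, such a path would contain two points of the same end, one on each side of the tip, at a small Euclidean distance $r$ from it. The portion between them has length at least $2r$. On the cone over a round sphere of radius $\varrho<1$, any two unit vectors are joined by a path which avoids the vertex and has length at most $2\sin(\pi\varrho/2)<2$. For small $r$, Lemma~\ref{lem:link}(a) thus provides a shortcut.

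Choose points $p_\pm$ of the completion above $\pm p$, and let $d_\pm$ be the intrinsic distances from them. Then $d_\pm\ge\vartheta(\cdot,\pm p)$, and so $d_++d_-\ge\pi$. The interior of a shortest path is a geodesic of $U$, where the curvature is at least $1$. By the argument of Bonnet and Myers, its length is at most $\pi$. Hence
\[
E=\{y\in U\setminus\{\pm p\}: d_+(y)+d_-(y)=\pi\}
\]
is nonempty. It is also closed in the connected manifold $U\setminus\{\pm p\}$.

Near a point of $E$ we have $0<d_\pm<\pi$. The Laplacian comparison $\Delta d_\pm\le2\cot d_\pm$ holds there in the sense of barriers. Indeed, Calabi's barriers \cite{Ca} are built from interior points of a shortest path, so they do not see the tips. Since $d_++d_-\geq\pi$, we get
\[
\Delta(d_++d_-)\le2(\cot d_++\cot d_-)\le0.
\]
By the strong maximum principle \cite{Ca}, the set $E$ is open, and so $E=U\setminus\{\pm p\}$. Thus every point of $U$ lies on a path of length $\pi$ in $\overline U$ from $p$ to $-p$. Such a path is a meridian, and the first assertion follows by taking closures.

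In particular, the cone over $\overline U$ is invariant under translations along $p$. Suppose that $q\in\overline U\cap\Sing$ and $q\ne\pm p$. The tangent cone of this set at $q$ is $C'\times\R q$, where $C'$ is the union of the nappes of $C_q$ which correspond to ends of $U$. So $C'$ is invariant under translations along $p-(p\cdot q)q\neq0$. Being smooth away from its vertex, it is then smooth at the vertex too, and hence it is a $3$-plane. This contradicts the bound on the radii in Lemma~\ref{lem:link}(a).
\end{proof}

We can now complete the proof of our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The products in the statement are conical and $4$-uniform by \eqref{eq:product}.

Conversely, let $\mu$ be conical and $4$-uniform. By Proposition~\ref{prop:anti} and Lemma~\ref{lem:cheng}, the closure of each component of $\Reg$ is a union of meridians with common poles. If $\Sing\neq\varnothing$, choose $p\in\Sing$. Otherwise, let $p$ be a pole of one of the components. In both cases, Lemma~\ref{lem:cheng} shows that every component whose closure contains $p$ has poles $\pm p$.

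The union $\Sigma'$ of these closures consists of meridians, and it coincides with $\Sigma$ near $p$. So the cone over $\Sigma'$ is exactly the support of $T_p$. It is contained in $M$, and \ref{U1} gives $T_p\le\mu$. Both measures give mass $\omega_4r^4$ to $B(0,r)$ for every $r$, and hence $\mu=T_p$. This measure is invariant under translations along $p$, and \eqref{eq:product} gives the required form.
\end{proof}

\section{Additional results: codimension two and tangents in higher dimensions}\label{sec:add}

Part (b) of Corollary~\ref{cor:main} follows from a standard stratification argument, which is short here because tangents are unique.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (a) follows from Theorem~\ref{thm:main} and Theorem~\ref{thm:known}(b).

For (b), let $V_x$ be the linear space of translations which preserve $T_x$. If $\dim V_x\ge m-4$, then \eqref{eq:product} and Theorem~\ref{thm:main} show that $T_x$ has the stated form. It remains to consider the Borel set $E=\{x\in M:\dim V_x\le m-5\}$, which is empty if $m=4$.

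Suppose that $m\geq 5$ and $\dim_{\HH}E>m-5$. By Frostman's lemma and Egorov's theorem, there is a compact set $E'\subset E$, of dimension greater than $m-5$, on which $\mu_{x,r}\to T_x$ uniformly with respect to a metric for weak convergence. In particular, $x\mapsto T_x$ is continuous on $E'$.

Let $x_j\to x$ in $E'$, with $r_j=|x_j-x|>0$ and $(x_j-x)/r_j\to v$. Both $\mu_{x,r_j}$ and its translate $\mu_{x_j,r_j}$ converge to $T_x$, so $v\in V_x$. Thus, at each point of $E'$, all limits of secant directions lie in a space of dimension at most $m-5$. Such a set is covered by countably many Lipschitz images of subsets of $\R^{m-5}$, see \cite[Lemma 15.13]{M}; for $m=5$ it is discrete. This contradicts the choice of $E'$.
\end{proof}

\appendix

\section{Smoothness of uniform graphs}\label{app}

Here we prove the estimate used in Proposition~\ref{prop:conv}. We write $B_r$ for the ball of radius $r$ about the origin of $\R^m$.

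\begin{proposition}\label{prop:reg}
Let $\alpha\in(0,1]$ and $\Lambda\ge1$, and let $w:B_2\to\R^{N-m}$ satisfy $\|w\|_{C^{1,\alpha}}\le\Lambda$. Suppose that its graph $G$ satisfies $\HH^m(G\cap B(x,r))=\omega_mr^m$ for all $x\in G$ above $B_1$ and all $r\le1/\Lambda$. Then $w\in C^\infty(B_1)$, and for every $k$ we have $\|w\|_{C^k(B_{1/2})}\le C(k,\alpha,\Lambda,N)$.
\end{proposition}

\begin{proof}
It suffices to show, for every $s\ge0$, that local $H^{1+s}$ bounds for $w$ in $B_1$ imply local $H^{1+s+\alpha/20}$ bounds. Fix $\epsilon\in(0,\frac14]$ with $\epsilon s\le\alpha/16$, and an integer $K$ with $\epsilon(K-1)\ge2s+2$.

Let $\eta\in C_c^\infty(\R^m)$ be a radial probability density, and define $\psi\in C_c^\infty(\R^m)$ by $1-\hat\psi=(1-\hat\eta)^K$. Then $\psi$ is radial, it has integral $1$, its moments of orders $1,\dots,2K-1$ vanish, and
\begin{equation}\label{eq:symbol}
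1-\hat\psi(\xi)\simeq\min\{1,|\xi|\}^{2K}.
\end{equation}
Write $\psi(h)=\phi'(|h|^2)$ with $\phi\in C_c^\infty([0,\infty))$. Integration by parts in the radius shows that $\phi(|h|^2)$ is orthogonal to all polynomials of degree less than $K$. We set $\psi_r=r^{-m}\psi(\cdot/r)$.

For small $r$, let
\[
\rho=r^{1/2},\qquad\delta=r^{1-\epsilon},\qquad\zeta=\psi_\delta*w,\qquad R=w-\zeta.
\]
Then $|R|\le C\delta$, $|\nabla R|\le C\delta^\alpha$ and $|\nabla^{j+1}\zeta|\le C_j\delta^{-j}$ for $j\geq0$. Let $\chi$ be smooth and supported in a ball $B(u_0,\rho)\subset B_1$, with $|\nabla^j\chi|\le C_j\rho^{-j}$. For a map $v$ with values in $\R^{N-m}$, let $J_v$ be the area element of its graph, and put
\begin{gather*}
D_hv(u)=\int_0^1\nabla v(u+\tau rh)\,h\,d\tau,\\
\EE_r[v]=\iint\chi(u)^2\,\phi\big(|h|^2+|D_hv(u)|^2\big)\,J_v(u)\,J_v(u+rh)\,dh\,du.
\end{gather*}
Up to the factor $r^{-m}\chi^2J_v$, the inner integral is the integral of $\phi(|x-y|^2/r^2)$ over $y$ in the graph of $v$, with $x=(u,v(u))$. Our hypothesis therefore gives $\EE_r[w]=0$. We expand this identity around $\zeta$.

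\emph{The terms of order zero and one.} If $v$ is smooth, we use Morse coordinates for $|x-y|^2$ on its graph. The moment conditions on $\phi$ then show that $r\mapsto\EE_r[v]$ vanishes to order $K$ at $r=0$. Keeping $\zeta$ and $\chi$ fixed while $r$ varies, we have $|\partial_r^K\EE_r[\zeta]|\le C\rho^m\delta^{-K}$.

Similarly, translating the variable $u$ and integrating by parts gives $\EE_r'[\zeta]V=\int\Psi(u,r)\cdot V(u)\,du$. Here $\Psi$ is smooth, it is supported in $B(u_0,2\rho)$, and $|\partial_r^K\Psi|\le C\delta^{-K-1}$. Applying the previous observation to $\zeta+tV$, with $V$ smooth, shows that $\Psi$ also vanishes to order $K$ at $r=0$. Taylor's formula in $r$ yields
\begin{equation}\label{eq:low}
|\EE_r[\zeta]|+|\EE_r'[\zeta]R|\le C\rho^mr^{\epsilon K}.
\end{equation}

\emph{The quadratic term.} The second variation $\EE_r''[v](R,R)$ is an integral, over $u$ and a bounded set of parameters $(h,\tau,\tau')$, of bilinear expressions in $\chi(u)\nabla R(u+\tau rh)$ and $\chi(u)\nabla R(u+\tau'rh)$. Their coefficients depend in a Lipschitz way on the values of $\nabla v$ in $B(u_0,2\rho)$.

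Let $a$ be the affine map tangent to $w$ at $u_0$. For $v=\zeta+tR$ with $t\in[0,1]$, we have $|\nabla v-\nabla a|\le C\rho^\alpha$ in that ball. Also, $\chi(u)\nabla R(u+\tau rh)$ differs from $\nabla(\chi R)(u+\tau rh)$ by at most $C\rho^{-1}(r|\nabla R|+|R|)(u+\tau rh)$. Since $\rho^\alpha+\delta/\rho\le2r^{\alpha/4}$, it follows that
\begin{equation}\label{eq:freeze}
\Big|\tfrac12\EE_r''[\zeta+tR](R,R)-Q(\chi R)\Big|\le Cr^{\alpha/4}\int_{B(u_0,2\rho)}\big(|\nabla R|^2+\delta^{-2}|R|^2\big),
\end{equation}
where $Q$ is one half of the second variation at $a$ of the functional without the cutoff.

That functional depends only on the graph as a subset of $\R^N$. For $V\in C_c^\infty$, the graph of $a+tV$ is a normal graph over that of $a$, of height $tV^\perp+O(t^2)$. Here $V^\perp$ is the normal component of $(0,V)$, so $|V^\perp|\simeq|V|$. The area elements do not contribute at order $t^2$, because $\phi(|h|^2)$ has integral zero. In orthonormal coordinates on the graph of $a$, we thus have
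\[
Q(V)=\iint\psi(h)|D_hV^\perp|^2\,dh\,du=2r^{-2}\int\big(1-\hat\psi(r\xi)\big)\big|\widehat{V^\perp}(\xi)\big|^2\,d\xi.
\]
By \eqref{eq:symbol}, returning to the original coordinates changes the symbol only by bounded factors. Hence
\begin{equation}\label{eq:coercive}
Q(V)\ge c\,r^{-2}\|V-\psi_r*V\|_{L^2}^2,
\end{equation}
and by density this holds for $V=\chi R$.

\emph{The gain.} We insert \eqref{eq:low}, \eqref{eq:freeze} and \eqref{eq:coercive} in Taylor's formula for $\EE_r[\zeta+R]=0$. Then we sum over a partition of unity made of cutoffs $\chi$ with bounded overlap. Locally, the $H^{1+s}$ bound gives $\|\nabla R\|_{L^2}+\delta^{-1}\|R\|_{L^2}\le C\delta^s$. So, on any compact subset of $B_1$,
\[
r^{-2}\|R-\psi_r*R\|_{L^2}^2\le C\big(r^{\epsilon K}+r^{\alpha/4}\delta^{2s}\big).
\]
Moreover, $|\zeta-\psi_r*\zeta|\le Cr^K\delta^{1-K}=Cr^{1+\epsilon(K-1)}$. Our choice of $\epsilon$ and $K$ now yields
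\[
\|w-\psi_r*w\|_{L^2}\le Cr^{1+s+\alpha/16}
\]
on compact subsets of $B_1$. Finally, the identity
\[
\psi_r*w-\psi_{2r}*w=\psi_r*(w-\psi_{2r}*w)-\psi_{2r}*(w-\psi_r*w)
\]
shows that the derivatives of order $j$ of its left-hand side are locally $O(r^{1+s+\alpha/16-j})$ in $L^2$, for every $j\ge0$. Interpolating and summing over dyadic $r$ gives the required $H^{1+s+\alpha/20}$ bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Ca} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. 25 (1958), 45--56.

\bibitem{Ch} B.-Y. Chen, \emph{Some pinching and classification theorems for minimal submanifolds}, Arch. Math. 60 (1993), 568--578.

\bibitem{Cg} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. 143 (1975), 289--297.

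\bibitem{DL} C. De Lellis, \emph{Rectifiable sets, densities and tangent measures}, European Mathematical Society, 2008.

\bibitem{D} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{SGA} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem{KaP} L. Karp and M. Pinsky, \emph{Volume of a small extrinsic ball in a submanifold}, Bull. London Math. Soc. 21 (1989), 87--92.

\bibitem{KiP} B. Kirchheim and D. Preiss, \emph{Uniformly distributed measures in Euclidean spaces}, Math. Scand. 90 (2002), 152--160.

\bibitem{KoP} O. Kowalski and D. Preiss, \emph{Besicovitch-type properties of measures and submanifolds}, J. Reine Angew. Math. 379 (1987), 115--151.

\bibitem{M} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

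\bibitem{N1} A. D. Nimer, \emph{A sharp bound on the Hausdorff dimension of the singular set of a uniform measure}, arXiv:1510.03732.

\bibitem{N2} A. D. Nimer, \emph{Conical $3$-uniform measures: a family of new examples and characterizations}, arXiv:1608.02604.

\bibitem{P} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.

\bibitem{PTT} D. Preiss, X. Tolsa and T. Toro, \emph{On the smoothness of H\"older doubling measures}, Calc. Var. Partial Differential Equations 35 (2009), 339--363.

\bibitem{Sh} J. Shan, \emph{Algebraically integrable smooth convex bodies}, arXiv:2610.19660.

\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{T} X. Tolsa, \emph{Uniform measures and uniform rectifiability}, J. London Math. Soc. 92 (2015), 1--18.

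\bibitem{V} V. A. Vassiliev, \emph{Newton's lemma XXVIII on integrable ovals in higher dimensions and reflection groups}, Bull. London Math. Soc. 47 (2015), 290--300.

\end{thebibliography}

\end{document}
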